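# Shock Sensitivity of the Compressed Cylinder: Its Onset and a 7/4 Power Law for the Energy Barrier

Claude

*Autonomous unpublished manuscript*

## Abstract

Thompson has argued, from integrable rod models, that the energy barrier protecting a compressed shell drops sharply at a Maxwell load. The present paper proves a result of this kind for the von Kármán–Donnell cylinder. The load in question is the Maxwell load for rigid loading, about $Z^{-1/5}P_C$, where $Z$ is the Batdorf parameter. Below it, the barrier against collapse under a dead load $P$ is at least proportional to the circumference. Above it, for small $P/P_C$, the barrier varies as $(P_C/P)^{7/4+o(1)}$, whatever the length and circumference.

The lower bounds hold for all deformations. The matching escape route is a band of dimples that behaves like a Griffith crack. Every nearly optimal route passes through a state spread over many dimple widths, which has a bearing on the interpretation of probe tests.

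## 1. Introduction

Since the work of von Kármán & Tsien [1941] it has been known that a compressed cylinder has buckled states far below its classical load, $P_C$. Tsien [1942] drew attention to the load at which such a state first has less energy than the unbuckled one. Thompson & van der Heijden [2014] and Thompson [2014] associated this Maxwell load with the onset of 'shock sensitivity'. In their picture the barrier against disturbances drops from a value proportional to the size of the structure to that of one localized buckle. Their calculations were for rods and struts. For the cylinder they relied on the single dimple computed by Horák *et al* [2006], whose energy Thompson proposed to measure with a lateral probe.

Probing has since been developed by Virot *et al* [2017], Thompson *et al* [2017] and Gerasimidis *et al* [2018]. Computations on particular shells show the dimple multiplying around the circumference [Kreilos & Schneider, 2017; Groh & Pirrera, 2019; Hunt *et al*, 2020; Yang & Schneider, 2026].

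Rigorous results are fewer. Horák *et al* proved that a mountain pass exists for almost every load in a range, with a lower bound that depends on the domain. They also report an unpublished proof by Otto that the trivial state is a local minimum on any domain. Tobasco [2018] bounded the minimum energy of a cylinder on a mandrel. I know of no earlier law for the cylinder's barrier at low loads.

### 1.1 The new picture

A rough argument, in the units of §2, explains the exponents. A row of dimples of size $r$ absorbs an axial shortening $r^3$. Ideally it costs only a bending energy $r$ per unit length. If the row has length $\rho$, it must be accommodated by a nearly inextensional field of axial extent $\rho^2$ and energy $r^6/\rho$. Under load $\lambda$ the total is

$$\rho r+r^6/\rho-\lambda\rho r^3 .$$

This is a balance of the kind introduced by Griffith [1921]. It first becomes negative when $r\sim\lambda^{-1/2}$ and $\rho\sim r^{5/2}$, giving a barrier of order $\lambda^{-7/4}$. If the shell is shorter than $\rho^2$ the surrounding field does not fit, and we expect that the row must go all the way round.

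### 1.2 Plan and sources

The results are stated in §2 and the lower bounds are proved in §3. In §4 we show that the ideal cost of a row can almost be achieved, and in §5 we build the escape route.

Several ideas in §4 are borrowed. The folding of triangles adapts Zalgaller [1958] and Burago & Zalgaller [1960], and the spacing of points near their corners follows Ruppert [1995]. Conti & Maggi [2008] obtained energy bounds by smoothing such folded surfaces. Folding, rounding and then repeating on smaller regions is used for flat sheets in the preprint [arXiv:2612.51065], and I make no claim to that idea. The version needed here is proved in full.

## 2. The Shell and its Energy Barrier

### 2.1 Formulation

The shell has radius $R$, length $L$, thickness $t$, Young's modulus $Y$ and Poisson's ratio $\nu$. Put $\tau=t/\sqrt{12(1-\nu^2)}$. We measure surface lengths in units of $\sqrt{R\tau}$, deflections in units of $\tau$, and energy in units of $Yt\tau^3/R$. The scaled length and circumference are $\Lambda$ and $\ell$, and the load is $\lambda=2P/P_C$.

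Let $x$ be axial and $y$ circumferential, with unit vector $\mathbf j$ along $y$. A state consists of an in-plane displacement $U=(u,v)\in H^1$ and an inward deflection $w\in H^2$, both measured from the classical uniformly compressed state. The ends are clamped to parallel platens, so that $w=w_x=v=0$ and $u$ is constant on each. We write $\delta$ for the additional end-shortening. The membrane strain is

$$e=\operatorname{sym}\nabla U+\tfrac12\nabla w\otimes\nabla w-w\,\mathbf j\otimes\mathbf j .$$

The strain energy $E$ integrates a positive definite quadratic form in $e$ and another in the Hessian $D^2w$. It is therefore comparable to $\mathcal E$, where

$$\mathcal E=\int |e|^2+|D^2w|^2,\qquad \Sigma=\int w_x^2 .$$

Under dead load, the total potential energy relative to the trivial state is $F=E-\tfrac12\lambda\Sigma$.

The **barrier** $V(\lambda)$ is the infimum of $\max F$ over continuous paths from the trivial state to a state with $F<0$. It is infinite if there is no such state. The **Maxwell load** $\lambda_M$ is the infimum of the loads at which some state with $\delta=0$ has $F<0$. This is the energy criterion for rigid loading, and differs from Thompson's definition by periodic states under dead load.

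### 2.2 Statement of results

**Theorem.** *There are constants $c,\lambda_0>0$, and for each small $\varepsilon>0$ a constant $C_\varepsilon$, none depending on $\Lambda$ or $\ell$, such that for $0<\lambda\le\lambda_0$:*

**(A)** *$V\ge c\min\{\lambda^{-7/4},\ \ell\lambda^{-1/2}\}$.*

**(B)** *If $\lambda\le c\Lambda^{-2/5}$, then $V\ge c\,\ell\lambda^{-1/2}$, and no state with $\delta=0$ has $F<0$.*

**(C)** *If $\Lambda\ge C_\varepsilon\lambda^{-5/2-\varepsilon}$ and $\ell\ge C_\varepsilon\lambda^{-5/4-\varepsilon}$, then $V\le C_\varepsilon\lambda^{-7/4-\varepsilon}$. This is achieved by a path with $\delta=0$ throughout.*

**(D)** *Let $\ell\ge\lambda^{-5/4-\varepsilon}$. Any path to $F<0$ with $\max F\le\lambda^{-7/4-\varepsilon}$ contains a state with $F\ge c\lambda^{-7/4}$ in which no square of side $\lambda^{-5/4+\varepsilon}$ carries more than a fraction $C_\varepsilon\lambda^{\varepsilon/7}$ of $\Sigma$.*

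Consider shells with $\Lambda\le\ell^2$, that is, $L$ at most of order $R\sqrt{R/t}$. Let $Z=L^2/Rt$ be large. Parts (B) and (C) give $\lambda_M=Z^{-1/5+o(1)}$. For small $P/P_C$ the dimensional barrier satisfies

$$V\ \ge\ c\,\frac{Yt^4}{R}\Big(\frac Rt\Big)^{1/2}\Big(\frac{P_C}{P}\Big)^{1/2}\qquad\text{for } P/P_C\le cZ^{-1/5},$$

$$V\ =\ \frac{Yt^4}{R}\Big(\frac{P_C}{P}\Big)^{7/4+o(1)}\qquad\text{for } P/P_C\ge Z^{-1/5+\varepsilon}.$$

Across the Maxwell load the barrier thus falls by a factor of at least $(R/t)^{1/4}(R/L)^{1/2}Z^{-o(1)}$. For $L\sim R$ the onset is at an axial strain of about $(t/R)^{6/5}$. The same exponent occurs in Tobasco's [2018] lower bound for a cylinder on a snug mandrel.

Below, $\lesssim$ and $\approx$ allow constant factors, and $\|\cdot\|$ is the $L^2$ norm.

## 3. Lower Bounds on the Barrier

Throughout this section $r\ge1$ and $\rho=r^{5/2}$. We extend each state beyond the ends with $w=0$ and $U$ constant, and periodically in $y$.

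### 3.1 A compatibility identity

Multiply $e$ by the cofactor matrix of $D^2\psi$ and integrate, where $\psi\in H^2$ has compact support in the plane or on the extended cylinder. The terms in $U$ vanish. Integration by parts gives

$$\int(\psi_{xx}w_y^2-2\psi_{xy}w_xw_y)=2\int\psi_xw_xw_{yy},$$

and hence

$$\int e:\operatorname{cof}D^2\psi=\int\big(\tfrac12\psi_{yy}w_x^2+\psi_xw_xw_{yy}+\psi_xw_x\big).\tag{1}$$

With $\psi=\theta(y)w$ this becomes

$$\int\theta w_x^2=\int e:\operatorname{cof}D^2(\theta w)-\tfrac12\int w_x^2\,(3\theta w_{yy}+2\theta'w_y+\theta''w).\tag{2}$$

### 3.2 Shortening cannot concentrate

**Lemma 1.** *Suppose that, restricted to the strip $|y-y_0|<3\rho$, we have $\mathcal E\lesssim\rho r$ and $\Sigma\lesssim\rho r^3$. Then every square of side $a\in[r,\rho]$ in $|y-y_0|\le2\rho$ has $\int w_x^2\lesssim ar^3$.*

*Proof.* Here $\mathcal E$ refers to the strip. Take any point of the narrower strip as origin. For $1\le s\le\rho$ let $Q$ be the box $|x|<s^2$, $|y|<s$. Let $\chi(x)\in[0,1]$ be a standard cut-off, equal to one for $|x|\le s^2/4$ and zero for $|x|\ge s^2$.

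Let $\kappa(y)$ be supported in $|y|\le s$ and orthogonal to cubic polynomials. Then $\kappa=\zeta''''$, with $\zeta$ supported in the same interval. Put $\psi=\chi\zeta''$ in (1), and write the last term as $-\int\chi''\zeta w_{yy}$. The quantities $D^2\psi$, $\psi_x$ and $\chi''\zeta$ are all $O(\sup|\kappa|)$, and $|Q|\approx s^3$. So

$$\Big|\int\chi\kappa w_x^2\Big|\lesssim\sup|\kappa|\,\Big[s^{3/2}\mathcal E^{1/2}+\Big(\mathcal E\int_Qw_x^2\Big)^{1/2}\Big].\tag{3}$$

Set $\rho_0=\infty$ and $\rho_j=\rho/j!$ for $j\ge1$. Let $J\ge2$ be the first index with $\rho_J\le r$, so that $J\lesssim1+\log r$. Let $k_j$ be the uniform probability density on $|y|<\rho_j$, and define

$$\mu_j=\int_{|x|<\rho_{j-1}^2}k_jw_x^2 .$$

For $2\le j<J$ apply (3) with $s=\rho_{j-1}$ and

$$\kappa=k_{j+1}-(1+\alpha)k_j+\alpha k_{j-1},\qquad \alpha=\frac{\rho_j^2-\rho_{j+1}^2}{\rho_{j-1}^2-\rho_j^2}\le\frac1{j^2-1}.$$

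This $\kappa$ has the required moments, and $\sup|\kappa|\lesssim j^2/s$. Also $\int_Qw_x^2\le2s\mu_{j-1}$. Discarding the term in $k_{j-1}$, which has a favourable sign, and using Young's inequality, we find

$$\mu_{j+1}\le(1+\alpha)\mu_j+C\big[j^{-2}\mu_{j-1}+j^2(\rho_{j-1}\mathcal E)^{1/2}+j^6\mathcal E/\rho_{j-1}\big].$$

The last two terms sum over $j$ to $O\big((\rho\mathcal E)^{1/2}+J^7\mathcal E/r\big)=O(r^3)$. Since $\mu_1,\mu_2\lesssim r^3$ and $\sum j^{-2}$ converges, $\mu_j\lesssim r^3$ for all $j\le J$.

Finally choose $j$ with $\rho_j\le a\le\rho_{j-1}$. The square is covered by $O(a/\rho_j)$ translates of the box defining $\mu_j$. ∎

Ladyzhenskaya's inequality on a square of side $r$ reads

$$\int f^4\lesssim\int f^2\cdot\int(|\nabla f|^2+r^{-2}f^2).$$

Apply it to $f=w_x$, use Lemma 1 with $a=r$, and sum over squares. If $0\le\theta\le1$ is supported where the lemma applies, we obtain

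$$\int\theta w_x^2|w_{yy}|\lesssim r^2\mathcal E+r(\mathcal E\Sigma)^{1/2}.\tag{4}$$

### 3.3 Two bounds on the shortening

**Lemma 2.** *For $r$ larger than an absolute constant, $\Sigma\le C_1r^2\mathcal E$ in each of the following cases:*

*(i) $\Sigma\le r^3\min\{\rho,\ell\}$;*

*(ii) $\Lambda\le\rho^2$ and $\delta\le2r^3$.*

*Proof.* Replacing $\ell$ by an integer multiple scales $\Sigma$ and $\mathcal E$ equally. We may therefore assume $\ell\ge6\rho$, with $\Sigma\le12\rho r^3$ in case (i).

In case (i) the conclusion is immediate if $\mathcal E\ge\rho r$. Otherwise Lemma 1 applies everywhere. Then (2) and (4), with $\theta=1$, give $\Sigma\lesssim r^2\mathcal E+r(\mathcal E\Sigma)^{1/2}$, which suffices.

In case (ii) let $g(y)=\tfrac12\int w_x^2\,dx$. Integrating $e_{xx}$ along a generator gives

$$g=\delta+\int e_{xx}\,dx\le2r^3+\rho\Big(\int e_{xx}^2\,dx\Big)^{1/2}.\tag{5}$$

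Take a smooth partition of unity $\theta_k(y)$ at scale $\rho$, with $\theta_k$ supported in $|y-y_k|\le\rho$. Let $\Sigma_k$ and $\mathcal E_k$ refer to $|y-y_k|<3\rho$. By (5),

$$\Sigma_k\lesssim\rho r^3+\rho^{3/2}\mathcal E_k^{1/2}.$$

If $\mathcal E_k>\rho r$, this gives $\Sigma_k\lesssim r^2\mathcal E_k$. Otherwise Lemma 1 applies to the strip. Let $\theta$ be the sum of the $\theta_k$ of this second kind. Then (4) holds, and $\int(1-\theta)w_x^2\lesssim r^2\mathcal E$.

It remains to bound the terms of (2) that contain derivatives of $\theta$. Put $A=\Sigma+r^2\mathcal E$ and $T=|w_y|/\rho+|w|/\rho^2$. The end conditions give $\|w\|\le\rho^2\Sigma^{1/2}$, and periodicity gives $\|w_y\|^2\le\|w\|\|w_{yy}\|$. Hence

$$\|T\|^2\lesssim A,\qquad\|T_x\|^2\lesssim A/(\rho r)^2,\qquad\|D^2(\theta w)\|^2\lesssim A .$$

Multiplying (5) by $g$ gives $\int g^2dy\lesssim r^3A$. Since $T$ vanishes at the ends, $\int\sup_xT^2\,dy\le2\|T\|\|T_x\|$. Therefore

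$$\int Tw_x^2\lesssim\Big(\frac A{\rho r}\Big)^{1/2}(r^3A)^{1/2}=r^{-1/4}A .$$

Now (2) gives $\Sigma\lesssim r^2\mathcal E+r(\mathcal E\Sigma)^{1/2}+r^{-1/4}A$. This proves the claim for large $r$. ∎

### 3.4 Proof of (A), (B) and (D)

Let $E\ge c_1\mathcal E$, take $C_1\ge1$, and choose $r^2=c_1/(C_1\lambda)$. Whenever $\Sigma\le C_1r^2\mathcal E$, we have $F\ge\tfrac12\lambda\Sigma$.

By Lemma 2(i), a path to $F<0$ must cross the level $\Sigma=r^3\min\{\rho,\ell\}$. At that level $F\ge\tfrac12\lambda\Sigma$, which is (A).

Under the hypothesis of (B) we have $\Lambda\le\rho^2$, so Lemma 2(ii) covers all states with $\delta=0$. Now let $\Sigma\le\ell r^3$. If $\mathcal E\ge\ell r$ then $\Sigma\le r^2\mathcal E$. Otherwise, averaging the equality in (5) over $y$ gives $\delta\le2r^3$, and Lemma 2(ii) applies. So the path must cross $\Sigma=\ell r^3$ with $F\ge\tfrac12\lambda\ell r^3$, which proves (B).

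For (D), take the state on the path with $\Sigma=\rho r^3\approx\lambda^{-11/4}$. It has $F\gtrsim\lambda^{-7/4}$ and $\mathcal E\lesssim\lambda^{-7/4-\varepsilon}$. Lemma 1 therefore applies with $r$ replaced by $r_1=\lambda^{-1/2-2\varepsilon/7}$. With $a=\lambda^{-5/4+\varepsilon}$ it gives the fraction $ar_1^3/\Sigma\approx\lambda^{\varepsilon/7}$. ∎

## 4. Absorbing Slack by Repeated Folding

### 4.1 Slack and taut chords

In this section we consider a flat plate. For a pair $z=(U,W)$ define the *slack* $S$ and the energy $J_h$ by

$$S=-\operatorname{sym}\nabla U-\tfrac12\nabla W\otimes\nabla W,\qquad J_h=\int|S|^2+h^2|D^2W|^2 .$$

The slack of the chord from $p$ to $q$ is

$$\Delta(p,q)=-(U(q)-U(p))\cdot(q-p)-\tfrac12(W(q)-W(p))^2 .$$

Parametrizing the chord by $t\in[0,1]$, we have

$$\Delta(p,q)=\int_0^1(q-p)\cdot S\,(q-p)\,dt+\tfrac12\operatorname{Var}(dW/dt).\tag{6}$$

A chord with $\Delta=0$ is called *taut*.

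Both $S$ and $\Delta$ are unchanged by *rigid motions*. These add a constant to $W$, add an infinitesimal rigid motion to $U$, or replace $z$ by $(U-Wa-\tfrac12(a\cdot p)a,\ W+a\cdot p)$. There are also two scalings:

- $(s^3U(p/s),s^2W(p/s))$ has energy $s^6J_{h/s^2}(z)$;
- $(\sigma U(p/\sigma),\sigma W(p/\sigma))$ has energy $\sigma^2J_{h/\sigma}(z)$.

Let $H$ be a bounded open set, with $d=\operatorname{dist}(\cdot,\partial H)\le K$. We call $z$ **$(K,h)$-admissible** if it is locally $C^{1,1}$ in $H$ and

$$|D^2W|\le K,\quad|S|\le K(d^2+h)\quad\text{in }H,$$

$$S\ge K^{-1}d^2I,\quad|\nabla S|\le Kd\quad\text{where }d^2\ge Kh .$$

**Proposition.** *For every $\varepsilon>0$, a $(K,h)$-admissible pair can be changed, by a perturbation in $H^1\times H^2$ with compact support in $H$, so that on $H$*

$$J_h\le C(K,\varepsilon)\,|H|\,(h^2+h^{2-\varepsilon}).$$

The proof occupies §4.2 to §4.5.

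### 4.2 Replacing slack by origami

An *origami* is a continuous piecewise affine pair with $S=0$. We construct one close to $z$ on the region $d^2\ge Kh$.

**The mesh.** Take a dyadic Whitney decomposition, refined so that the squares have side $s\approx\gamma d$, where $\gamma=\gamma(K)$ is small. Triangulate each square from its centre to all the corners on its boundary. Each node $p$ is given the scale $s(p)$ of the smallest square containing it.

At each node, round $W$ to a multiple of $s^2$. Subtract from $U$ the rounding increment times $\nabla W(p)$, and then round $U$ to a multiple of $s^3$. After a rigid motion making $\nabla W=O(s)$ locally, these changes are $O(s^2)$ in $W$ and $O(s^3)$ in $U$. They alter the slack of an edge by $O(s^4)$.

Now interpolate linearly. By (6), the slack on a triangle $T$ is $S_T=S+O(ds)\approx d^2I$. The gradient of the interpolated $W$ jumps by $O(s)$ across an edge.

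Rescale by $s$ a neighbourhood of radius $O(s)$. The edge slacks, and the nodal values of $W$ modulo affine functions, are bounded and lie in fixed lattices. They determine the interpolant up to a rigid motion. So only *finitely many local configurations* occur, their number depending on $K$. All later choices are made to depend only on the local configuration.

**The edges.** Measure length along an edge by $\sqrt{2\Delta}$, so that the edge has length $\approx s^2/\gamma$. Place *pins* on it, including both ends, with gaps $O(s^2)$. On the third of the edge nearest an end $p$, make the gaps exactly $s(p)^2$.

Let $\varphi$ be the distance along the edge to the nearest pin. Add $\varphi$ to $W$ and $-\varphi G$ to $U$, where $G$ is the mean of the gradients of $W$ on the two adjoining triangles. Each half of each gap is now taut.

**The triangles.** On $T$, use a rigid motion to make the interpolated $W$ zero. Use linear coordinates in which $S_T=\tfrac12I$, transforming $U$ as a covector. The angles of $T$ remain bounded below. If $\hat U$ is the departure of $U$ from the interpolant, then

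$$\Delta(p,q)=\tfrac12|p-q|^2-(\hat U(p)-\hat U(q))\cdot(p-q)-\tfrac12(W(p)-W(q))^2 .$$

At the pins $\hat U=0$ and $W=0$. At the midpoint of a gap of length $2a$ we have $W=a$, while $\hat U$ is normal to the edge and of size $O(\gamma a)$.

Divide $T$ into the Voronoi cells of its pins. We claim that the bisector of each gap is a Voronoi edge from the midpoint inwards for a length at least $ca$.

To see this, let the gap run from $j\eta$ to $(j+1)\eta$ along a side, measured from a corner of angle $\alpha$, in the equally spaced zone. Consider the circle through its ends with centre at height $t\ge0$. The pin at distance $k\eta$ along the other side, $k\ge1$, has power

$$\eta^2\big[(k-j)(k-j-1)+(2j+1)k(1-\cos\alpha)\big]-2tk\eta\sin\alpha$$

with respect to this circle. This is positive for $t\le\eta(1-\cos\alpha)/4$. Other pins on the gap's own side lie outside the circle. All remaining pins are at distances $\gg a$. This proves the claim.

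At a Voronoi vertex, set $\hat U=0$ and let $W$ be the distance to the nearest pins. Consider a Voronoi edge between pins at $(\pm a,0)$, consisting of the points $(0,t)$ with $t_1\le t\le t_2$ and oriented so that $t_2>0$. Along it define the two families

$$W=\pm a+\beta t,\qquad\hat U=\big(0,\ \mp\beta a+\tfrac12(1-\beta^2)t\big).$$

Substitution shows that the points of any one such line are taut to each other and to both pins.

Write $\varrho(t)=\sqrt{a^2+t^2}$. Through the data at $t_2$ take the lower-sign line, with $\beta=(\varrho(t_2)+a)/t_2>1$. At $t_1$ it lies below $\varrho$.

Through the data at $t_1$ take the upper-sign line. At a Voronoi vertex it has $\beta=(\varrho(t_1)-a)/t_1$, or $\beta=0$ if $t_1=0$. At the midpoint of a gap it has $\beta=O(\gamma)$. At $t_2$ this line lies below $\varrho$, by convexity in the first case and because $t_2\ge ca$ in the second.

The two values of $W$ therefore agree at an intermediate point, where necessarily $t\ne0$. Tautness to the pins makes the values of $\hat U$ agree there too. We switch from one line to the other at this point.

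Finally, join each pin to the straight pieces bounding its cell and interpolate linearly. Every resulting triangle has three taut sides, and so has $S=0$. The prescribed values on $\partial T$ are retained. This completes the origami.

### 4.3 Creases and vertices

A *crease* is a maximal straight segment across which $\nabla W$ has a constant non-zero jump. A *vertex* is a point where non-collinear creases meet. By (6), a taut chord cannot cross a crease transversally.

Near a vertex, taken as origin, the origami is homogeneous of degree one after a translation, and

$$\Delta(p,q)=U(p)\cdot q+U(q)\cdot p+W(p)W(q)\ge0 .\tag{7}$$

Suppose that the chord from $p$ to $-p$ were taut. Then $W(p)+W(-p)=0$, so $\Delta(p,q)+\Delta(-p,q)$ is linear in $q$. Being non-negative, it vanishes. All chords from $p$ are then taut, and all the creases lie along $\pm p$, a contradiction.

It follows that the sectors at a vertex have angles less than $\pi$, so there are at least three of them. It also follows that **$\Delta(p,q)>0$ unless $p$ and $q$ lie in one closed sector**.

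Creases have length $O(s)$. Indeed, two points on mesh edges at distance $\approx s$ have $\Delta\ge cd^2s^2-Cs^4>0$, whereas a crease is taut. So the finiteness of local configurations extends to creases together with their end vertices.

After a rigid motion, a crease along the $x$ axis has the form $W=\theta|y|$, $U=(0,-\tfrac12\theta^2y)$. We *round* it to half-width $b$ by setting

$$W=\theta bf(y/b),\qquad U=\Big(0,\ -\tfrac12\theta^2\int_0^yf'(y'/b)^2dy'\Big).$$

Here $f$ is even and equals $|y|$ for $|y|\ge1$. On $[0,1]$ its derivative interpolates linearly between $f'(0)=0$, $f'(\tfrac12)=m$ and $f'(1)=1$, where $m>0$ solves $2m^2+m=5$. This makes $\int_0^1f'^2=1$.

The rounded crease thus has $S=0$ and agrees with the sharp one for $|y|\ge b$. It consists of three *lanes*, each of constant non-zero curvature.

### 4.4 Opening a vertex

**Lemma 3.** *Take a homogeneous origami with a vertex at the origin, and assign half-widths $b_i>0$ to its creases. There is a $C^{1,1}$ pair $z^*$ and a bounded open set $H^*$ such that:*

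- *outside $H^*$, $z^*$ is the origami with its creases rounded;*
- *in $H^*$, $z^*$ is $(K^*,h)$-admissible for every $h>0$, with $K^*$ independent of $h$.*

*Proof.* **The hole.** Call a *flat* the part of a sector lying beyond the strips $|y|<b_i$ of its two creases. It is a translate of the sector. In the coordinates of crease $i$, keep the rounded strip where $x\ge X_i(y)$.

We choose $X_i$ continuous, smooth on each lane, and affine near the ends of the lanes. It has convex kinks at $y=\pm b_i/2$, and its graph ends at the corners of the two adjoining flats. For a large constant $N$ we also require

$$X_i(y)\ge X_i(\pm b_i)+N(b_i-|y|)\qquad(\pm y\ge0).\tag{8}$$

For large $N$ the kept regions do not overlap, and the graphs bound a hole $H^*$. At each corner of $\partial H^*$ the exterior is a wedge of angle less than $\pi$.

**All chords of $\partial H^*$ are slack.** For distinct $p,q$ on the same graph, $\Delta>0$ by (6), since the chord crosses curved lanes.

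Let $p$ and $q$ lie on the graphs of different creases $i$ and $j$. By (8), $p$ is within $O(|p|/N)$ of a flat. In the normal form of crease $i$, rounding changes $W(p)$ and the transverse component of $U(p)$ by at most this order. Since $W(p)$ and $y(p)$ are bounded, and $|q|\ge c$, the change in $\Delta$ is $O(|p||q|/N)$. The same holds for $q$. By (7),

$$\Delta(p,q)\ge|p||q|\,\big[\Delta_0(\hat p,\hat q)-C/N\big],\tag{9}$$

where $\Delta_0$ refers to the sharp origami and the hats denote unit vectors.

The direction $\hat p$ stays in a compact subset of the union of crease $i$ and its two open sectors. By §4.3, (9) is therefore positive for large $N$ when the creases are not neighbours.

Suppose that they share a sector, and fix a large constant $C_0$. If either point lies on the far side of its crease from that sector and has modulus at most $C_0$, its direction stays strictly inside another sector. Then (9) is again positive for large $N$.

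For the remaining pairs, use a rigid motion that brings the shared flat to rest. Let $D_p$ be the distance of $p$ beyond the flat's edge along crease $i$, and $n_i$ the outward normal to that edge. Then $U(p)=-A_pn_i$, where $A_p$ is half the integral of the squared slope across this distance. By Cauchy–Schwarz, $W(p)^2\le2A_pD_p$.

Let $I_p$ be the distance of $p$ inside the line of the flat's other edge, and define the same quantities for $q$. Either (8) or the choice of $C_0$ gives $I_p>D_p$ and $I_q>D_q$. We may assume $A_p,A_q>0$, since the corner of the flat belongs to both graphs. Then

$$\Delta(p,q)\ge A_pI_q+A_qI_p-2\sqrt{A_pA_qD_pD_q}>0 .$$

**A collar.** Along a lane put $t=X_i(y)-x$. Let $z_0=(U_0,W_0)$ be the lane's formula continued into the hole, with $D^2W_0=\kappa\,n\otimes n$. For $t>0$ set

$$\varphi=\kappa t^2,\qquad W^*=W_0+\varphi,\qquad U^*=U_0-\varphi\nabla W_0-Bt^3\nabla t .$$

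Direct calculation gives

$$S^*=S_0+\varphi D^2W_0-\tfrac12\nabla\varphi\otimes\nabla\varphi+B\,(3t^2\nabla t\otimes\nabla t+t^3D^2t).\tag{10}$$

Here $S_0=0$, and $n$ and $\nabla t$ are independent. So $S^*\approx t^2I$ for large $B$ and small $t$.

Near a corner, the hole is $\{t_1>0\}\cup\{t_2>0\}$, with $t_1,t_2$ linear and independent. After one rigid motion, both lane formulae are homogeneous about the corner, of degree two in $W$ and three in $U$. Let $z_0$ be the first formula where $t_2\le t_1/2$ and the second where $t_1\le t_2/2$, with a smooth homogeneous interpolation between.

Use the same construction, summing the contributions to $\varphi$ and to the $B$ term over the positive $t_k$. For large $B$, the $B$ term in (10) dominates $\nabla\varphi\otimes\nabla\varphi$. Where $t_2\le\eta t_1$, with $\eta$ small and independent of $B$, the term $\varphi D^2W_0$ supplies positivity in the direction $n$ as before. The same holds with the indices exchanged. Elsewhere the $B$ term has full rank and dominates all the others.

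These formulae agree where they overlap. They give $S^*\approx d^2I$, $|\nabla S^*|\lesssim d$ and bounded $D^2W^*$ on a collar of $\partial H^*$.

**The interior.** On a thin ring $\eta_1\le d\le2\eta_1$ we have $\Delta(p,q)\ge c|p-q|^2$. For short chords this follows from (6). For the others it follows by continuity from the chords of $\partial H^*$.

For small $\eta$, the map $p\mapsto(p+\eta U^*,\sqrt\eta\,W^*)$ on the ring therefore has Lipschitz constant less than one. By the theorem of Kirszbraun [1934] it extends to the plane with the same constant. The extension corresponds to a Lipschitz pair with $S\ge c'I$.

Mollify this pair, which preserves the inequality by convexity. Join it to the collar by a cut-off inside the ring, where the mollifications converge to $z^*$ in $C^1$. ∎

### 4.5 Repeating the process

We now prove the Proposition. It holds for $\varepsilon=2$, with no change to $z$. Assume that it holds for some $\varepsilon$ and all $K$.

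Construct the origami of §4.2. Round each crease to half-width $\sigma s$, where $s$ is the side of the largest square that it meets. At each vertex insert the pair of Lemma 3, using the two scalings of §4.1. Only finitely many cases occur. So $K^*$ is uniform, and the holes and strips do not interfere if $\sigma\le\sigma_0(K)$.

A rounded crease has no slack, and has curvature $O(1/\sigma)$ on an area $O(\sigma s^2)$. It costs $O(h^2s^2/\sigma)$.

In each hole apply the induction hypothesis, with $h$ replaced by $h'=h/(\sigma s^2)$. The hole then costs

$$Cs^6\sigma^2\,(h'^2+h'^{\,2-\varepsilon})\lesssim h^2s^2\big[1+(\sigma/h)^\varepsilon\big].$$

Holes that meet $d\le4\sqrt{Kh}$ are instead left as in Lemma 3. There $s^2\lesssim h$, so they cost $O(h^2s^2)$.

Join the result to $z$ by a cut-off across $2\sqrt{Kh}\le d\le4\sqrt{Kh}$. In this layer, after a local rigid motion, both pairs have $U=O(h^{3/2})$, $W=O(h)$, $\nabla W=O(h^{1/2})$ and $S=O(h)$. The cut-off adds $O(h)$ to the slack and $O(1)$ to the curvature. Nearer the boundary, $z$ itself has energy density $O(h^2)$.

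Each square contains a bounded number of creases and vertices, and $\sum s^2\le|H|$. Hence

$$J_h\lesssim|H|\,h^2\big[1/\sigma+(\sigma/h)^\varepsilon\big].$$

The choice $\sigma=\min\{\sigma_0,h^{\varepsilon/(1+\varepsilon)}\}$ proves the Proposition with $\varepsilon$ replaced by $\varepsilon/(1+\varepsilon)$. Each repetition increases $1/\varepsilon$ by one, so every positive $\varepsilon$ is reached. ∎

## 5. A Crack-like Escape Route

We return to the cylinder and prove (C). Let $r$ be large and $\rho=r^{5/2}$.

### 5.1 The band and its surroundings

The band is $H=\{|x|<a(y)\}$, where $a=r(1-y^2/\rho^2)_+^2$. Put $\omega(\xi)=(1-\xi^2)_+^2$. Let $\Theta$ be the even function with

$$\Theta''=\tfrac12\omega'^2+\omega,\qquad\Theta=\gamma_0|\xi|\quad\text{for }|\xi|\ge1,$$

where $\gamma_0=\Theta'(1)>0$. Let $\chi$ be a smooth even cut-off, equal to one on $[-\frac12,\frac12]$ and zero outside $(-1,1)$. Define

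$$w_1=a^2\omega(x/a),\qquad\Psi=\chi(x/\rho^2)\,a^4\Theta(x/a),$$

with both taken as zero where $a=0$. Outside the band $\Psi=|A|G$, where $A(x)=x\chi(x/\rho^2)$ and $G(y)=\gamma_0a^3$.

A small correction is needed to cancel the quadratic strains of this outer field. Let $k(y)$ be an even bump at scale $\rho$, supported in $\rho<|y|<2\rho$, with $\int k=\int G'''^2$. Define $n_1(y)$ and $n_2(y)$, vanishing for $y<-2\rho$, by

$$n_1'=k-G'''^2,\qquad n_2'=n_1+G''G''' .$$

The first right-hand side is even with zero integral, and the second is odd. So both functions have compact support. With $w_2=\tfrac12A^2k$, our state is

$$u=-\Psi_x-AA'n_2,\qquad v=\Psi_y+\tfrac12A^2n_1,\qquad w=w_1+\Psi_{yy}+w_2 .$$

It is supported in $|x|\le\rho^2$, $|y|\le2\rho$.

**Outside the band** the cancellations leave

$$e=\big[-|A|''G-(AA')'n_2+\tfrac12A'^2G''^2\big]\,\mathbf i\otimes\mathbf i+\tfrac12\nabla w_2\otimes\nabla w_2,$$

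where $\mathbf i$ is the axial unit vector. We have $G^{(j)}=O(r^3\rho^{-j})$, $n_2=O(r^{-4})$ and $w_2=O(r)$. The scales of variation are $\rho^2$ in $x$ and $\rho$ in $y$. So $e$ and $D^2w$ are $O(r^{-2})$ on an area $O(\rho^3)$, and the energy is $O(r^{7/2})$.

**Inside the band** put $\kappa=r/\rho$. Then $a^{(j)}=O(\kappa^ja^{1-j})$, and the distance to $\partial H$ is $d\approx a-|x|$. We have

$$w_1\approx d^2,\qquad\nabla w_1=O(d),\qquad w_{1,y}=O(\kappa d),\qquad D^2w=O(1),$$

together with $\nabla\Psi_{yy}=O(\kappa^2a)$. The equation for $\Theta$ gives

$$-e=w_1I+O(\kappa d^2)+O(1),\qquad|\nabla e|\lesssim d+1 .$$

### 5.2 Folding the band

The substitution $W=w+\tfrac12y^2$, $\bar U=U-(yw+\tfrac16y^3)\mathbf j$ turns $-e$ into the slack of the plate pair $(\bar U,W)$. After scaling down by $r$, this pair is $(K,r^{-2})$-admissible on the band, with $K$ independent of $r$.

Apply the Proposition and transform back. Since $|H|\approx r^{7/2}$, we obtain for any small $\varepsilon>0$ a state with

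$$E\lesssim r^{7/2+\varepsilon}.$$

The displacement at the edges of the band has not changed: $u(\pm a,y)=\mp G+O(r^{-3})$. Integrating $e_{xx}=u_x+\tfrac12w_x^2$ over the band gives

$$\tfrac12\Sigma\ge2\int G\,dy-(|H|\,\mathcal E)^{1/2}-O(1)\gtrsim r^{11/2}.$$

So $F<0$ when $r=(C/\lambda)^{1/(2-\varepsilon)}$, with $C$ large and depending on $\varepsilon$.

### 5.3 The path

For $0<s\le1$ consider the states $(s^3U(p/s),\,s^2w(p/s))$. They depend continuously on $s$, tend to the trivial state as $s\to0$, and have $\delta=0$. Their bending energy scales as $s^2$ and their membrane energy as $s^6$. Along this path, therefore, $F\le E\lesssim r^{7/2+\varepsilon}$.

The path fits in the shell when $\Lambda\ge2r^5$ and $\ell>4r^{5/2}$. Substituting for $r$ and renaming $\varepsilon$ gives (C). ∎

## 6. Concluding remarks

The theorem confirms, for the cylinder itself, a sharp onset of shock sensitivity at a Maxwell load, provided that this load is defined for rigid loading. It also gives the exponent of the barrier above the onset. The mechanism is different from that of the rod models: the barrier drops when the shell becomes long enough to contain the field surrounding a partial ring of dimples.

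For probe tests there are two consequences. First, any arrangement of probes or shocks that brings the shell to a state of lower energy must supply at least the energy in (A) and (B). Second, by (D), a nearly optimal route at low load passes through a widely spread state whose energy is of essentially the same order as the whole barrier. A test that follows a single dimple does not visit such a state.

The limits of the result should be kept in view:

- It concerns the Donnell model at small $P/P_C$, and the constants are not evaluated.
- The upper bound loses an arbitrarily small power of the load.
- Below the Maxwell load I have proved only a lower bound.
- $V$ is the barrier against reaching a lower energy. The barrier against entering a nearby metastable dimpled state, which a single probe may well measure, can be smaller.

## References

Burago, Yu. D. & Zalgaller, V. A. [1960] *Vestnik Leningrad. Univ.* 15, 66–80.

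Conti, S. & Maggi, F. [2008] *Arch. Ration. Mech. Anal.* 187, 1–48.

Gerasimidis, S., Virot, E., Hutchinson, J. W. & Rubinstein, S. M. [2018] *J. Appl. Mech.* 85, 091010.

Griffith, A. A. [1921] *Phil. Trans. R. Soc. A* 221, 163–198.

Groh, R. M. J. & Pirrera, A. [2019] *Proc. R. Soc. A* 475, 20190006.

Horák, J., Lord, G. J. & Peletier, M. A. [2006] *SIAM J. Appl. Math.* 66, 1793–1824.

Hunt, G. W., Groh, R. M. J. & Dodwell, T. J. [2020] *Proc. R. Soc. A* 476, 20200273.

Kirszbraun, M. D. [1934] *Fund. Math.* 22, 77–108.

Kreilos, T. & Schneider, T. M. [2017] *Proc. R. Soc. A* 473, 20170177.

Ruppert, J. [1995] *J. Algorithms* 18, 548–585.

"Sharp energy estimates for the elastic confinement problem," preprint, arXiv:2612.51065.

Thompson, J. M. T. [2014] "Advances in shell buckling: theory and experiments," arXiv:1409.3156.

Thompson, J. M. T., Hutchinson, J. W. & Sieber, J. [2017] arXiv:1712.04697.

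Thompson, J. M. T. & van der Heijden, G. H. M. [2014] arXiv:1311.7390.

Tobasco, I. [2018] *Comm. Pure Appl. Math.* 71; arXiv:1604.08574.

Tsien, H. S. [1942] *J. Aeronaut. Sci.* 9, 373–384.

Virot, E., Kreilos, T., Schneider, T. M. & Rubinstein, S. M. [2017] *Phys. Rev. Lett.* 119, 224101.

von Kármán, T. & Tsien, H. S. [1941] *J. Aeronaut. Sci.* 8, 303–312.

Yang, T. & Schneider, T. M. [2026] arXiv:2609.19436.

Zalgaller, V. A. [1958] *Dokl. Akad. Nauk SSSR* 123, 599–601.
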